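\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Poi}{\operatorname{Poi}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Optimal Bounds for Testing Succinct Classes of Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many samples are needed to decide whether an unknown distribution on $[n]$ belongs to a given class or is $\eps$-far from it in total variation distance. We assume only that the class has metric entropy at most $k$. We prove that $O(\sqrt{nk}/\eps+k/\eps^2+\sqrt n/\eps^2)$ samples suffice for \emph{every} such class. A bound of this form was known, up to logarithmic factors, for one-dimensional histograms. We also determine the sample complexity of the hardest class of entropy $k$ up to a universal constant factor, for both standard and tolerant testing. The case $k=0$ closes the logarithmic gap for tolerant identity testing left open by Canonne, Jain, Kamath and Li. As applications, we settle up to logarithmic factors the sample complexity of testing histograms in any dimension, decision tree distributions, mixtures of product distributions, and piecewise polynomials.
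\end{abstract}

\section{Introduction}

\subsection{Background and Motivation}

Before replacing a dataset by a histogram, a decision tree or a mixture model, one would like to know that a model of the chosen size fits it. Distribution testing formalizes this check. Let $\cC$ be a nonempty class of distributions on $[n]=\{1,\dots,n\}$. An \emph{$(\eta,\eps)$-tester} for $\cC$ receives i.i.d.\ samples from an unknown $p$. With probability at least $2/3$, it must accept if $\TV(p,\cC)\le\eta$ and reject if $\TV(p,\cC)>\eps$. We write $T(\cC,\eta,\eps)$ for the least number of samples used by such a tester. The standard problem has $\eta=0$, and the problem with $\eta>0$ is called \emph{tolerant}.

For learning there is a general answer: a class with $e^k$ members can be learned from $O(k/\eps^2)$ samples, whatever its structure. Near-optimal testers, in contrast, have depended on the structure of the class. In a prominent example, Canonne, Diakonikolas, Kane and Liu~\cite{CDKL22} proved that testing histograms with $k$ intervals takes
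\[
\widetilde\Theta\bigl(\sqrt{nk}/\eps+k/\eps^2+\sqrt n/\eps^2\bigr)
\]
samples. Their algorithm repeatedly subdivides the at most $k$ intervals that contain a breakpoint, so it is tied to the order of the line.

This paper asks what succinctness alone implies. \emph{How many samples suffice to test an arbitrary class whose members can be described with about $k$ bits?} It turns out that the bound for histograms holds for all such classes.

\subsection{Our Results}

\begin{definition}[Entropy]
Given $n$ and $\eps$, a class $\cC$ has \emph{entropy at most $k$} if there is a set of at most $e^k$ distributions (a \emph{cover}) such that every member of $\cC$ is within total variation distance $\zeta:=\eps^2/\sqrt n$ of one of them. Let $T(n,k,\eta,\eps)$ be the maximum of $T(\cC,\eta,\eps)$ over these classes.
\end{definition}

Throughout, $c_0>0$ is a small universal constant, and
\[
n\ge2,\qquad 0\le k\le n,\qquad 0<\eps\le c_0,\qquad 0\le\eta\le c_0\eps,\qquad \xi:=\eta/\eps^2 .
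\]
Larger $k$ adds nothing, since $O(n/\eps^2)$ samples suffice to learn any distribution.

\begin{theorem}[Main Result]\label{thm:main}
Every class of entropy at most $k$ has an $(\eta,\eps)$-tester with sample complexity
\[
O\left(\frac{\sqrt{nk}}{\eps}+\frac{k+\sqrt n}{\eps^2}+n(\xi+\xi^2)\right).
\]
Some class with at most $e^k$ members requires $\Omega(\bar m)$ samples, where
\[
\bar m=\frac{\sqrt{nk}}{\eps\log n}+\frac{k+\sqrt n}{\eps^2}+\frac{n(\xi+\xi^2)}{\log n}.
\]
If $\bar m\ge n^{\gamma}(k+\sqrt n)/\eps^2$ for a constant $\gamma>0$, then $T(n,k,\eta,\eps)=\Theta_\gamma(\bar m)$.
\end{theorem}

For example, if $\eta=0$ and $n^{\gamma}/\eps^2\le k\le n^{1-\gamma}\eps^2$, the answer is $\Theta_\gamma(\sqrt{nk}/(\eps\log n))$.

Theorem~\ref{thm:main} follows from a characterization with no gap in any regime. Put $m_0=\sqrt n/\eps^2$ and $g(x)=x/\log(1+x)$, with $g(0)=1$. For real $m\ge m_0$ define
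\begin{equation}\label{eq:par}
\lambda=\frac mn,\quad \ell=1+\log\frac m{m_0},\quad
L=\ell+\min\Bigl\{\log\frac1\eps,\ \frac{\ell^{3/2}}{\sqrt\lambda}\Bigr\},\quad
\rho(m)=\frac1{\sqrt{\lambda L}}+\frac1{\lambda L}.
\end{equation}
Informally, $m$ samples give access to about $L$ moments of $p$, and these moments resolve relative changes of size $\rho(m)$ in its probabilities.

\begin{theorem}[Main Result, Exact Form]\label{thm:exact}
Let $m^*=m^*(n,k,\eta,\eps)$ be the least $m\ge m_0$ such that
\begin{equation}\label{eq:crit}
\eta\,\rho(m)\le\eps^2\qquad\text{and}\qquad k\,g(\rho(m))\le m\eps^2 .
\end{equation}
Then $T(n,k,\eta,\eps)=\Theta(m^*)$, with universal constants. The lower bound holds for a class with at most $e^k$ members.
\end{theorem}

For a class with one member, this is tolerant identity testing. Canonne, Jain, Kamath and Li~\cite{CJKL22} determined its complexity within a factor $\log n$ and asked for that factor to be removed. Theorem~\ref{thm:exact} removes it. For constant $\eps$, for instance, the complexity is
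\[
\Theta\Bigl(\sqrt n+\frac{\eta n}{\log(2+\eta\sqrt n)}\Bigr),
\]
so neither of the two earlier bounds is tight for all $\eta$.

Theorem~\ref{thm:exact} concerns the hardest class of a given entropy, and a particular class can be easier. Many standard classes, however, are essentially as hard as possible. An \emph{$s$-histogram} on a $d$-dimensional grid is a distribution that is constant on each part of a partition into at most $s$ axis-parallel boxes. It is \emph{hierarchical} if the partition arises by repeatedly cutting a box in two. Hierarchical histograms include all histograms on a line. On $\{0,1\}^d$ they are the distributions computed by decision trees with at most $s$ leaves.

\begin{theorem}[Applications]\label{thm:app}
Let $1\le s\le cn/\log^2(n/\eps)$ for a small constant $c>0$, and let $\cC$ be one of the following classes:
\begin{enumerate}
\item[(i)] $s$-histograms on a grid with $n$ points, of any dimension;
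\item[(ii)] hierarchical $s$-histograms on such a grid;
\item[(iii)] mixtures of $s$ product distributions on $\{0,1\}^d$, where $n=2^d$;
\item[(iv)] piecewise polynomial distributions on $[n]$ with at most $s$ pieces of constant degree.
\end{enumerate}
Then, up to factors polylogarithmic in $n/\eps$,
\[
T(\cC,\eta,\eps)=\sqrt{ns}/\eps+(s+\sqrt n)/\eps^2+n(\xi+\xi^2).
\]
For class (ii) and $\eta=0$, the tester runs in time polynomial in its sample size.
\end{theorem}

Our general tester enumerates the cover and so is not efficient. Appendix~\ref{app:app} shows that an efficient proper learner in Hellinger distance yields an efficient tester.

\subsection{Overview of Techniques}

\paragraph{Sample Complexity Lower Bound.}
We perturb each probability of the uniform distribution by an independent factor $1+t_i$. In a NO instance, a constant fraction of the $t_i$ equal $\pm\Theta(\eps)$. In a YES instance, a few spikes with $|t_i|\gtrsim\rho$ reproduce the same low-order moments. This is the shape of the instances in~\cite{CDKL22}. We obtain the spikes by duality from Bernstein's inequality, which lets us choose their range and the number of matched moments optimally.

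If the tolerance covers the mass of the spikes, the hard class consists of the uniform distribution alone. Otherwise it consists of $e^{\Theta(k)}$ random YES instances. As long as the sample carries much less than $k$ bits of information about the instance, this finite class looks like the whole YES ensemble.

\paragraph{Sample-Optimal Tester.}
The framework of~\cite{ADK15} learns a hypothesis $q$ close to $p$ in $\chi^2$ divergence and then tests this closeness. For a general class the first step is too expensive, because an unseen spike contributes to $\chi^2$ quadratically. We use the \emph{Huber divergence}
\[
\Phi_R(p\|q)=\sum_i\frac{(p_i-q_i)^2}{Rq_i+|p_i-q_i|},
\]
which charges relative errors quadratically below $R$ and linearly above $R$. The spikes then do not have to be located at all. We prove two statements about it.

First, every class of entropy $k$ can be learned to Huber divergence about $\eta+k/(m\log(1+R))$. The learner uses multiplicative weights with clipped likelihood ratios. Clipping makes it robust, but the usual mixture prediction no longer conserves the total weight. We restore conservation by solving one scalar equation in each coordinate.

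Second, for $R=\eps+\rho(m)$, we can distinguish $\Phi_R(p\|q)\ll\eps^2/R$ from $\norm{p-q}_1\ge\eps$ with $O(m)$ samples. As a function of $\sqrt{p_i}$, each term of $\Phi_R$ is comparable to a product of two shifted Huber functions. We replace both factors by band-limited functions. The product is then an entire function of $p_i$, and its unbiased estimator has a variance given by a Gaussian integral over the complex plane.

The learner is accurate enough for the tester when~\eqref{eq:crit} holds, up to constants.

\subsection{Prior and Related Work}

Histogram testing was introduced in~\cite{ILR12}, improved in~\cite{CDGR18}, and settled on the line up to logarithmic factors in~\cite{CDKL22}. Other general approaches to testing a class need a $\chi^2$ learner~\cite{ADK15}, a decomposition into intervals~\cite{CDGR18}, or Fourier sparsity~\cite{CDS18}. The work~\cite{DKP19} on multidimensional histograms treats a different problem: it assumes that $p$ is a histogram and tests identity.

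We know of two earlier routes for an arbitrary class with $e^k$ members, $k\ge1$. A union bound over the high-confidence identity tester of~\cite{DGPP18} uses $O((\sqrt{nk}+k)/\eps^2)$ samples. This exceeds our bound by a factor of up to $1/\eps$, even ignoring logarithms. Learning in total variation and then applying~\cite{CJKL22} costs a further $n^{2/3}k^{1/3}/\eps^{4/3}$ samples.

Tolerant identity testing with $\eta=\Theta(\eps)$ goes back to~\cite{VV11}. Tolerance in other distances is studied in~\cite{DKW18}, and Gaussian analogues in~\cite{KMWB25}. Huber-type statistics appear in~\cite{GP22} and, through a data-dependent normalization, in~\cite{CJKL22}.

We build on several known ideas. The learner combines the progressive mixture rule (see~\cite{YB99}) with Huber's clipped likelihood ratios~\cite{Hub65}; for robust learners in Hellinger distance see~\cite{BBS17,CL26}. Estimating a nonsmooth functional through an unbiased estimator of a smooth approximation is the method of~\cite{LNS99,JVHW15,WY16}. The reduction from identity to uniformity is Goldreich's~\cite{Gol16}. Moment matching by duality follows~\cite{LNS99,WY16,CJKL22}, and soft covering is a standard tool of information theory~\cite{HV93,Cuf13}. We prove the versions that we use.

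\subsection{Preliminaries}

Logarithms are natural, $u$ is the uniform distribution, and $\TV(p,q)=\frac12\norm{p-q}_1$. The letter $C$ denotes universal constants that may change between occurrences, and $\asymp$ denotes equality up to such constants.

Let $\phi_R(t)=t^2/(R+|t|)$, a convex and $1$-Lipschitz function. We have $\Phi_R(p\|q)=\sum_iq_i\phi_R(p_i/q_i-1)$, with terms where $q_i=0$ read as $p_i$. So $\Phi_R$ is an $f$-divergence: it is jointly convex and does not increase when one randomized map is applied to both arguments. The Lipschitz property and Cauchy--Schwarz give
\begin{equation}\label{eq:phi}
\Phi_R(p\|q)\le\Phi_R(h\|q)+\norm{p-h}_1,\qquad \Phi_R(p\|q)\ge\phi_R(\norm{p-q}_1).
\end{equation}
The function $g$ is increasing, $g(x)/x$ is decreasing, and $1\le g(x)\le1+x$. In particular $g(x+1)\le2g(\max\{x,1\})\le3g(x)$.

\begin{fact}\label{fact:rho}
For $m\ge m_0$, the quantities in~\eqref{eq:par} satisfy the following.
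\begin{enumerate}
\item[(i)] $\rho$ is continuous, and $\rho(Am)\le A^{-1/4}\rho(m)$ for $A\ge1$.
\item[(ii)] $\rho(m)\le\sqrt{n/m}+n/m\le2\eps\sqrt n$.
\item[(iii)] $\min\{L,L^{2/3}\lambda^{1/3}\}\le2\ell$.
\item[(iv)] $m^*\le4n/\eps^2$, and $L=O(\log n)$ whenever $m\le4n/\eps^2$.
\end{enumerate}
\end{fact}
\begin{proof}
(i) holds because $\sqrt\lambda L$ increases with $m$, and (ii) because $L\ge1$. For (iii), if $\lambda\ge\ell$ then $L\le2\ell$, and otherwise $L\le2\ell^{3/2}/\sqrt\lambda$. For (iv), $\rho(4n/\eps^2)\le\eps$, so~\eqref{eq:crit} holds at $4n/\eps^2$. Up to that point $\ell=O(\log n)$, and either $\log(1/\eps)\le\log n$ or $\lambda\ge n$.
\end{proof}

\section{Main Algorithmic Result: Optimal Tester for Arbitrary Classes}\label{sec:ub}

\subsection{Learning in Huber Divergence}

\begin{lemma}[Learning Lemma]\label{lem:learn}
Let $\cC_0$ be a set of at most $e^k$ distributions with full support, and let $R>0$. Given $m$ samples from any $p$, \textsc{Huber-Learn} outputs a distribution $q$ such that, for every $h\in\cC_0$,
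\[
\E\,\Phi_R(p\|q)\le9\norm{p-h}_1+\frac{8k}{m\log(1+R)} .
\]
\end{lemma}

\begin{algorithm}[ht]
\caption{\textsc{Huber-Learn}}
\begin{algorithmic}[1]
\State Let $\kappa(t)=Rt/(R+|t|)$, and let $w$ be the uniform distribution on $\cC_0$.
\For{$j=1,\dots,m$}
\State Find a distribution $q^j$ for which $\sum_hw(h)\,\kappa(h_i/q^j_i-1)$ does not depend on $i$.\label{line:balance}
\State For each $h$, let $M^j_h(i)=1+\frac14\bigl(\kappa(h_i/q^j_i-1)-\sum_{i'}q^j_{i'}\,\kappa(h_{i'}/q^j_{i'}-1)\bigr)$.
\State Draw $x_j\sim p$, and set $w(h)\gets w(h)M^j_h(x_j)$ for each $h$.
\EndFor
\State \Return $q=\frac1m\sum_jq^j$.
\end{algorithmic}
\end{algorithm}

\begin{proof}
We first check that Line~\ref{line:balance} has a solution for any probability vector $w$. For each $i$, the map $y\mapsto\sum_hw(h)\kappa(h_i/y-1)$ is a continuous decreasing bijection from $(0,\infty)$ onto $(-\frac R{1+R},R)$. Call its inverse $y_i(\cdot)$. The function $\beta\mapsto\sum_iy_i(\beta)$ decreases continuously from $\infty$ to $0$. Choose $\beta$ where it equals $1$, and take $q^j_i=y_i(\beta)$.

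Fix a round and a member $h$. Write $q=q^j$, $M=M_h^j$, $t_i=h_i/q_i-1$ and $\bar\kappa=\sum_iq_i\kappa(t_i)$. We have $-1\le\kappa(t_i)\le\max\{t_i,0\}$, so $|\bar\kappa|\le1$ and $M\ge1/2$. Put $z_i=\kappa(t_i)/(4-\bar\kappa)$. Then $z_i$ has the sign of $t_i$, and
\[
M(i)=\frac{1+z_i}{1+\sum_{i'}q_{i'}z_{i'}},\qquad \frac{|\kappa(t_i)|}5\le|z_i|\le\frac{\min\{|t_i|,R\}}3 .
\]
Using $\log(1+z)\le z\le(1+z)\log(1+z)$, we get
\begin{align*}
\sum_ih_i\log M(i)&\ge\sum_iq_i\bigl[(1+t_i)\log(1+z_i)-z_i\bigr]
\ge\sum_iq_i(t_i-z_i)\log(1+z_i)\\
&\ge\frac23\sum_iq_i|t_i|\log(1+|z_i|)\ge\frac2{15}\log(1+R)\,\Phi_R(h\|q).
\end{align*}
The last step uses $\log(1+|z_i|)\ge(|z_i|/R)\log(1+R)$ and $t\kappa(t)=R\phi_R(t)$. Since $-\frac R{1+R}\le z_i\le R$, we also have $|\log(1+z_i)|\le\log(1+R)$. Hence
\begin{equation}\label{eq:gain}
\sum_ip_i\log M(i)\ge\log(1+R)\Bigl(\frac2{15}\Phi_R(h\|q)-\norm{p-h}_1\Bigr).
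\end{equation}

Line~\ref{line:balance} ensures that $\sum_hw(h)M^j_h(i)=1$ for every $i$, so $w$ remains a probability vector. The weight of $h$ starts at $e^{-k}$ or more, and therefore $\sum_j\log M^j_h(x_j)\le k$. Since $x_j$ is independent of $q^j$, taking expectations and applying~\eqref{eq:gain} gives
\[
\frac1m\sum_j\E\,\Phi_R(h\|q^j)\le\frac{15}2\Bigl(\norm{p-h}_1+\frac k{m\log(1+R)}\Bigr).
\]
Convexity and~\eqref{eq:phi} finish the proof.
\end{proof}

\subsection{Identity Testing with Huber Tolerance}

The test statistic comes from the next lemma, which is proved in Appendix~\ref{app:est}.

\begin{lemma}\label{lem:est}
There are universal constants $b_2\ge b_1>0$ with the following property. Let $\mu_0,\omega>0$ and $\tau=\omega^{-2}+\sqrt{\mu_0}/\omega$. There is a function $\hat f\colon\mathbb Z_{\ge0}\to\mathbb R$ such that, for every $\mu\ge0$ and $X\sim\Poi(\mu)$,
\begin{gather*}
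b_1\phi_\tau(\mu-\mu_0)\le\E\hat f(X)\le b_2\phi_\tau(\mu-\mu_0),\\
\Var\hat f(X)\le C\exp\bigl(C\min\{\omega^2,\omega^{4/3}\mu^{1/3}\}\bigr)\cdot\mu\cdot\min\Bigl\{1,\frac{\mu+(\mu-\mu_0)^2}{\tau^2}\Bigr\}.
\end{gather*}
\end{lemma}

\begin{lemma}[Testing Lemma]\label{lem:test}
Let $c_1=b_1/(48b_2)$, $m\ge m_0$ and $R=\eps+\rho(m)$. There is an algorithm \textsc{Huber-Test} that is given $q$ and $O(m)$ samples from $p$. With probability at least $0.9$, it accepts if $\Phi_R(p\|q)\le c_1\eps^2/R$ and rejects if $\norm{p-q}_1\ge\eps$.
\end{lemma}

\begin{proof}
\textbf{Reduction to the uniform distribution.}
Let $y_i=2nq_i+2$, so that $\sum_iy_i=4n$. Reserve disjoint blocks of $[4n]$ of sizes $\lfloor y_i\rfloor$. Given a sample, replace it with probability $1/2$ by a uniform element of $[n]$, and call the result $i$. With probability $\lfloor y_i\rfloor/y_i\ge2/3$, output a uniform element of block $i$. Otherwise output a uniform element outside all the blocks.

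This map sends $q$ to the uniform distribution $u$ on $[4n]$. If it sends $p$ to $p'$, then $\Phi_R(p'\|u)\le\Phi_R(p\|q)$. Summing over the blocks gives $\norm{p'-u}_1\ge\norm{p-q}_1/3$.

\medskip\noindent\textbf{The statistic.}
Let $A$ be a large constant. Draw $\Poi(4Am)$ samples from $p'$, rejecting if this number exceeds $8Am$, which has probability $O(1/A)$. The counts $X_i$ are independent Poisson variables with means $\mu_i=4Amp'_i$. Set $\mu_0=A\lambda$ and choose $\omega$ so that $\tau=R\mu_0$, that is,
\[
(\omega^2\mu_0)^{-1/2}+(\omega^2\mu_0)^{-1}=R .
\]
As $R\ge\rho(m)$, we have $\omega^2\le L/A$. Define
\[
Z=\sum_i\hat f(X_i),\qquad G=\sum_i\phi_\tau(\mu_i-\mu_0)=4Am\,\Phi_R(p'\|u),\qquad G_0=\frac{m\eps^2}R .
\]
Then $b_1G\le\E Z\le b_2G$. We accept if and only if $Z\le b_1AG_0/6$.

\medskip\noindent\textbf{The variance.}
Let $S=m/m_0=e^{\ell-1}$. The constants below do not depend on $A$ once $A$ is large. Suppose first that $\mu_i\le2\mu_0$. By Fact~\ref{fact:rho}(iii), the exponent in Lemma~\ref{lem:est} is at most $CA^{-1/3}\ell\le\ell$. Since $\min\{1,x^2/\tau^2\}\le2\phi_\tau(x)/\tau$,
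\[
\Var\hat f(X_i)\le CS\bigl(1/R^2+\phi_\tau(\mu_i-\mu_0)/R\bigr).
\]
Suppose next that $\mu_i>2\mu_0$. Then $\mu_i/2\le\mu_i-\mu_0\le\mu_i$. Since $1/\tau\le\omega^2$,
\[
\mu_i\min\Bigl\{1,\frac{\mu_i+\mu_i^2}{\tau^2}\Bigr\}\le\Bigl(1+\frac1\tau\Bigr)\mu_i\min\Bigl\{1,\frac{\mu_i}\tau\Bigr\}\le8(1+\omega^2)\,\phi_\tau(\mu_i-\mu_0).
\]
Also $(1+\omega^2)e^{C\omega^2}\le e^L\le eS/\eps$. So in this case $\Var\hat f(X_i)\le C(S/\eps)\phi_\tau(\mu_i-\mu_0)$. Summing over $i$,
\[
\Var Z\le C\Bigl(\frac{Sn}{R^2}+\frac{SG}R+\frac{SG}\eps\Bigr)\le C(G_0^2+G_0G).
\]
The last step uses $Sn\le S^2n=m^2\eps^4$, then $S\le m\eps^2$, and then $S/\eps=G_0R/(\eps\sqrt n)\le3G_0$, which follows from Fact~\ref{fact:rho}(ii).

\medskip\noindent\textbf{Correctness.}
If $\Phi_R(p\|q)\le c_1\eps^2/R$, then $G\le4c_1AG_0$ and $\E Z\le b_1AG_0/12$. If $\norm{p-q}_1\ge\eps$, then~\eqref{eq:phi} and $R\ge\eps$ give $G\ge4Am\phi_R(\eps/3)\ge AG_0/3$, so the threshold is at most $b_1G/2$. In both cases Chebyshev's inequality bounds the error probability by $O(1/A)$.
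\end{proof}

\subsection{Main Testing Algorithm}

\begin{algorithm}[ht]
\caption{\textsc{Test-Class}}
\begin{algorithmic}[1]
\State Let $m=\lceil Am^*\rceil$ for a large constant $A$, and let $R=\eps+\rho(m)$.
\State Take a cover of $\cC$ and replace each of its members $h$ by $(1-\zeta)h+\zeta u$. Call the result $\cC_0$.
\State Run \textsc{Huber-Learn} with $\cC_0$, $R$ and $m$ samples, obtaining $q$.
\State \textsf{Reject} if $\TV(q,\cC)>\eps/2$.\label{line:check}
\State Output the answer of \textsc{Huber-Test} on $q$, using fresh samples.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:exact}]
We analyze \textsc{Test-Class}.

\medskip\noindent\textbf{Completeness.}
Suppose that $\TV(p,\cC)\le\eta$. Then some $h\in\cC_0$ has $\norm{p-h}_1\le2\eta+4\zeta$. By~\eqref{eq:crit} and Fact~\ref{fact:rho},
\[
\eta R\le(c_0+A^{-1/4})\eps^2,\qquad \zeta R\le3\eps^3,\qquad \frac{k\,g(R)}m\le\frac{3k\,g(\rho(m^*))}{Am^*}\le\frac{3\eps^2}A .
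\]
For small $c_0$ and large $A$, Lemma~\ref{lem:learn} therefore gives $\E\,\Phi_R(p\|q)\le c_1\eps^2/(10R)$. So $\Phi_R(p\|q)\le c_1\eps^2/R$ with probability at least $0.9$. On this event, \eqref{eq:phi} and $\phi_R(\eps/2)\ge\eps^2/(6R)$ imply $\norm{p-q}_1\le\eps/2$. Then $\TV(q,\cC)\le\eps/4+\eta\le\eps/2$, and Line~\ref{line:check} does not reject. By Lemma~\ref{lem:test}, the algorithm accepts with probability at least $0.8$ overall.

\medskip\noindent\textbf{Soundness.}
Suppose that $\TV(p,\cC)>\eps$. If Line~\ref{line:check} does not reject, then $\norm{p-q}_1\ge\eps$. In that case \textsc{Huber-Test} rejects with probability at least $0.9$.

\medskip\noindent\textbf{Sample complexity.}
Both stages use $O(m)=O(m^*)$ samples.
\end{proof}

\section{Sample Complexity Lower Bound}\label{sec:lb}

Set $\alpha=400\eps$. A \emph{prior} is a compactly supported law $\pi$ on $[-1,\infty)$ with $\E_\pi t^2\le4\alpha^2$. It is a \emph{NO prior} if it gives mass at least $1/4$ to each of $\alpha$ and $-\alpha$. One example is the uniform law $\pi_\pm$ on $\{\alpha,-\alpha\}$.

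A prior defines a random measure $P$ on $[n]$ by $P_i=(1+t_i)/n$, with $t_i\sim\pi$ independent. Since $\E\bigl|\norm P_1-1\bigr|\le2\alpha$, we have $\norm P_1\in[1/2,2]$ with probability at least $0.99$. Write $\bar P=P/\norm P_1$. Given $m$, let $\Q_P=\bigotimes_i\Poi(mP_i)$. For a law $\Pi$ on measures, let $\Q_\Pi=\E_{P\sim\Pi}\Q_P$, and define $\Q_\pi$ in the same way.

\begin{lemma}\label{lem:lecam}
Let $n$ be sufficiently large and $m\ge100$. Let $\cC$ have entropy at most $n/800$, and let $\pi_1$ be a NO prior. Suppose that, with probability at least $0.95$, a measure $P\sim\Pi$ satisfies $\norm P_1\ge1/2$ and $\TV(\bar P,\cC)\le\eta$. If $\TV(\Q_\Pi,\Q_{\pi_1})\le0.1$, then $T(\cC,\eta,\eps)>m/4$.
\end{lemma}

\begin{proof}
Draw $P$ from $\pi_1$ and fix a distribution $h$. Call the pair $(2j-1,2j)$ \emph{opposed} if $(t_{2j-1},t_{2j})$ equals $(\alpha,-\alpha)$ when $h_{2j-1}\le h_{2j}$, or equals $(-\alpha,\alpha)$ when $h_{2j-1}>h_{2j}$. There are at least $n/3$ pairs, each opposed independently with probability at least $1/16$. By a Chernoff bound, at least $n/96$ are opposed, except with probability $e^{-n/384}$.

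If $\norm P_1\le2$, each opposed pair contributes at least $\alpha/n$ to $\norm{\bar P-h}_1$, so that $\TV(\bar P,h)\ge\alpha/192>2\eps$. A union bound over the cover shows that $\TV(\bar P,\cC)>\eps$ with probability at least $0.98$.

Now suppose that a tester uses at most $m/4$ samples. Counts drawn from $\Q_P$, listed in random order, form $\Poi(m\norm P_1)$ i.i.d.\ samples from $\bar P$. Run the tester if there are enough of them, and reject otherwise. When $\norm P_1\ge1/2$, there are enough with probability at least $0.99$. The acceptance probability is thus at least $0.95\cdot0.99\cdot\frac23>0.62$ under $\Q_\Pi$, and at most $\frac13+0.02$ under $\Q_{\pi_1}$. This contradicts $\TV(\Q_\Pi,\Q_{\pi_1})\le0.1$.
\end{proof}

The next lemma supplies the hard priors. It is proved in Appendix~\ref{app:mm}.

\begin{lemma}\label{lem:priors}
There is a universal $c_2\in(0,1)$ with the following property. If $m\ge m_0$ and $c_2\rho(m)\ge3\alpha$, then there are a prior $\pi_0$ and a NO prior $\pi_1$ such that
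(i) $\pi_0$ is supported on $\{0\}\cup\{t:|t|\ge c_2\rho(m)\}$, and
(ii) $\TV(\Q_{\pi_0},\Q_{\pi_1})\le0.01$.
\end{lemma}

To turn a prior into a small class we use soft covering.

\begin{lemma}\label{lem:soft}
Let $P^1,\dots,P^M$ be independent measures drawn from a prior $\pi$, where $M\ge2$, and let $I=2m\,\E_\pi[t^2/g(|t|)]$. Then
\[
\E\,\TV\Bigl(\frac1M\sum_j\Q_{P^j},\ \Q_\pi\Bigr)\le M^{-1/4}+\frac{2(I+1)}{\log M}.
\]
\end{lemma}

\begin{proof}
Let $\Lambda(P,x)=\Q_P(x)/\Q_\pi(x)$. Under the joint law in which $P$ comes from $\pi$ and $x\sim\Q_P$,
\[
\E\log\Lambda=\E\,\KL(\Q_P\|\Q_\pi)\le\E\,\KL(\Q_P\|\Q_u)=m\,\E_\pi[(1+t)\log(1+t)-t]\le I .
\]
For the last step, the integrand is at most $t\log(1+t)=t^2/g(t)$ when $t>0$, and at most $t^2\le2t^2/g(|t|)$ when $-1\le t\le0$. The negative part of $\log\Lambda$ has mean at most $\sup_{y}y\log(1/y)<1$. So Markov's inequality gives $\Pr[\Lambda>\sqrt M]\le2(I+1)/\log M$ under the joint law.

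The quantity to be bounded is $\frac12\E\bigl|\frac1M\sum_j\Lambda(P^j,x)-1\bigr|$, where $x\sim\Q_\pi$ is independent of the $P^j$. For fixed $x$ the summands are i.i.d.\ with mean $1$. Split each according to whether it exceeds $\sqrt M$. The small parts have variance at most $\sqrt M$, so their average has mean absolute deviation at most $M^{-1/4}$. The average of the large parts has mean absolute deviation at most twice its mean. Averaged over $x$, that mean is the probability bounded above.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:exact}]
Let $A$ be a large constant. Testing the class $\{u\}$ requires $\Omega(m_0)$ samples~\cite{Pan08}, so we may assume that $m^*\ge Am_0$. Fact~\ref{fact:rho}(iv) then gives $\sqrt n\ge A/4$, so $n$ is large. Put $m=m^*/A$ and $\rho=\rho(m)$. By continuity, one of the inequalities in~\eqref{eq:crit} is an equality at $m^*$. By Fact~\ref{fact:rho}(i), one of the following two regimes applies. In each we find a class that needs more than $m/4$ samples.

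\medskip\noindent\textbf{Regime I ($\eta\rho\ge A^{1/4}\eps^2$).}
Here $\rho\ge A^{1/4}\eps$, so Lemma~\ref{lem:priors} applies. For $P$ drawn from $\pi_0$,
\[
\E\norm{P-u}_1=\E_{\pi_0}|t|\le\frac{4\alpha^2}{c_2\rho}\le\frac\eta{100}.
\]
Since $\TV(\bar P,u)\le\norm{P-u}_1$, with probability at least $0.98$ we have both $\norm P_1\ge1/2$ and $\TV(\bar P,u)\le\eta$. Lemma~\ref{lem:lecam} now applies to $\cC=\{u\}$. It applies equally to any class of entropy at most $n/800$ that contains $u$.

\medskip\noindent\textbf{Regime II ($k\,g(\rho)\ge Am\eps^2$).}
We have $g(\rho)\le1+\rho\le3\sqrt n$ and $m\eps^2\ge\sqrt n$, so $k\ge A/3$. If $\rho\le1$, take $\pi_0=\pi_1=\pi_\pm$. If $\rho>1$, then $c_2\rho\ge3\alpha$ because $c_0$ is small, and we take the priors of Lemma~\ref{lem:priors}. In the first case $g(\rho)\le2$, and in the second $g(c_2\rho)\ge c_2g(\rho)$. In both, the quantity in Lemma~\ref{lem:soft} for $\pi_0$ satisfies
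\[
I\le Cm\eps^2/g(\rho)\le Ck/A .
\]
Draw $M=\lfloor e^{k/800}\rfloor$ measures $P^j$ from $\pi_0$, and let $\Pi$ be their empirical law. For large $A$, Lemma~\ref{lem:soft} gives $\E\,\TV(\Q_\Pi,\Q_{\pi_0})\le0.02$. The expected fraction of indices with $\norm{P^j}_1<1/2$ is at most $0.01$. Fix an outcome for which this distance and this fraction sum to at most $0.03$, and set
\[
\cC=\{\bar P^j:\norm{P^j}_1\ge1/2\}.
\]
Then $|\cC|\le e^{k/800}\le e^{n/800}$ and $\TV(\Q_\Pi,\Q_{\pi_1})\le0.04$. Lemma~\ref{lem:lecam} completes the proof.
\end{proof}

We can now read off the explicit bounds.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Fact~\ref{fact:rho}(ii), $\rho(m)\le\sqrt{n/m}+n/m$ and $g(\rho(m))\le2+2n/m$. So a large constant multiple of the claimed upper bound satisfies~\eqref{eq:crit}.

At $m=m^*$, Fact~\ref{fact:rho} shows that $L$ and $\log(1+\rho)$ are $O(\log n)$. The first inequality of~\eqref{eq:crit} gives $\lambda L\ge\max\{\xi,\xi^2\}$. The second gives $m\eps^2\ge k$ and $m\eps^2=\Omega(kn/(m\log^2n))$. Hence $m^*=\Omega(\bar m)$.

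Finally, suppose that $\bar m\ge n^\gamma(k+\sqrt n)/\eps^2$, and let $m=A\bar m$ with $A$ large in terms of $\gamma$. Then $L\ge\gamma\log n$, so $\lambda L\ge A\gamma(\xi+\xi^2)$. This gives the first inequality of~\eqref{eq:crit}. For the second, assume $k>0$ and put $y=m\eps^2/k\ge An^\gamma$. The first term of $\bar m$ gives $n/m\le y\log^2n/A^2$, so
\[
\rho\le1+\frac2{\lambda L}\le1+\frac{2y\log n}{\gamma A^2}\le\gamma y\log n .
\]
Since $\gamma y\log n\ge n^\gamma$, we conclude that $g(\rho)\le g(\gamma y\log n)\le y$. Thus $m^*\le A\bar m$.
\end{proof}

\appendix
\section*{APPENDIX}

\section{Deferred Proof from Section~\ref{sec:ub}}\label{app:est}

\begin{proof}[Proof of Lemma~\ref{lem:est}]
Let $a=\sqrt{\mu_0}$ and $r=1/\omega$, so that $\tau=r^2+ra$. Define
\[
\psi(z)=\int_0^\omega\frac{1-\cos tz}{t^2}\,dt,\qquad F(z)=\psi(z-a)\,\psi(z+a).
\]
Both functions are entire and even. So $F(z)=f(z^2)$ for an entire function $f(w)=\sum_jf_jw^j$ with real coefficients. We take
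\[
\hat f(x)=\sum_{j\le x}f_j\,(x)_j,\qquad\text{where }(x)_j=x(x-1)\cdots(x-j+1).
\]

\noindent\textbf{The size of $f$.}
For real $x$ we have $\psi(x)=|x|\int_0^{\omega|x|}(1-\cos y)y^{-2}dy\asymp x^2/(r+|x|)$. With $\theta=\sqrt\mu$, this gives $f(\mu)\asymp(\mu-\mu_0)^2/\bigl((r+|\theta-a|)(r+\theta+a)\bigr)$. The denominator equals $r^2+2r\max\{\theta,a\}+|\mu-\mu_0|$. Since $2r|\theta-a|\le r^2+|\mu-\mu_0|$, it lies between $\tau+|\mu-\mu_0|$ and twice that value. Hence
\begin{equation}\label{eq:size}
f(\mu)\asymp\phi_\tau(\mu-\mu_0).
\end{equation}

\noindent\textbf{The derivative of $f$.}
For complex $z$ let $e(z)=\exp(\omega|\operatorname{Im}z|)$ and $\chi(z)=\min\{1,\omega|z|\}$. We claim that
\[
|\psi''(z)|\le e(z)\chi(z)/|z|,\qquad|\psi'(z)|\le2e(z)\chi(z),\qquad|\psi(z)|\le2|z|e(z)\chi(z).
\]
The first bound follows from $\psi''(z)=\int_0^\omega\cos(tz)\,dt=\sin(\omega z)/z$. Integrating along $[0,z]$ gives $|\psi'(z)|\le\omega|z|e(z)$. On the real line $|\psi'(x)|=\bigl|\int_0^{\omega x}\sin(y)\,dy/y\bigr|\le2$, and integrating $\psi''$ vertically from there gives $|\psi'(z)|\le2e(z)$. This proves the second bound. Integrating it along $[0,z]$ gives the third.

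Let $V=e(z)^2\chi(z-a)\chi(z+a)$. If $|z|\ge a/2$, then $|z\pm a|\le3|z|$, and the product rule gives $|F'(z)|\le C|z|V$. If $|z|<a/2$, then $|y\pm a|\in[a/2,3a/2]$ for all $y$ on the segment $[0,z]$. So $|F''(y)|\le CV$ on this segment, and $F'(0)=0$ again gives $|F'(z)|\le C|z|V$.

Now let $w=z^2$, so that $f'(w)=F'(z)/(2z)$. We have $\chi(y)\le2|y|/(r+|y|)$ and $(r+|z-a|)(r+|z+a|)\ge\tau+|w-\mu_0|$. Therefore
\begin{equation}\label{eq:der}
|f'(w)|\le C\exp\bigl(2\omega|\operatorname{Im}\sqrt w|\bigr)\min\{1,|w-\mu_0|/\tau\}.
\end{equation}

\noindent\textbf{Moments of the estimator.}
Let $N$ be a standard complex Gaussian, with $\E|N|^2=1$, and put $W=\mu+\sqrt\mu N$. Comparing coefficients in
\[
\E\bigl[(1+x)^X(1+y)^X\bigr]=e^{\mu(x+y+xy)}=\E\,e^{xW+y\overline W}
\]
gives $\E[(X)_i(X)_j]=\E[W^i\overline W^j]$ for all $i,j\ge0$. So the identities
\[
\E\hat f(X)=f(\mu),\qquad\E\hat f(X)^2=\E|f(W)|^2
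\]
hold with any real polynomial in place of $f$. To extend them to $f$, note that $|f(w)|\le4|w-\mu_0|e^{2\omega\sqrt{|w|}}$, and that $\sum_j|f_j||w|^j\le2\max_{|w'|=2|w|}|f(w')|$ by Cauchy's estimates. The partial sums of $f(W)$ thus converge in $L^2$. The partial sums of $\hat f(X)$ are then Cauchy in $L^2$, and both identities pass to the limit.

The first identity and~\eqref{eq:size} prove the claim about the mean. For the variance, expand $f$ around $\mu$ and use $\E[N^i\overline N^j]=j!\,\mathbf 1\{i=j\}$:
\[
\Var\hat f(X)=\sum_{j\ge1}\frac{\mu^jf^{(j)}(\mu)^2}{j!}\le\mu\sum_{j\ge1}\frac{\mu^{j-1}f^{(j)}(\mu)^2}{(j-1)!}=\mu\,\E|f'(W)|^2 .
\]
Let $Y=|\operatorname{Im}\sqrt W|$. By~\eqref{eq:der}, Cauchy--Schwarz, and $(\E|W-\mu_0|^4)^{1/2}\le C(\mu+(\mu-\mu_0)^2)$,
\[
\E|f'(W)|^2\le C\bigl(\E e^{8\omega Y}\bigr)^{1/2}\min\Bigl\{1,\frac{\mu+(\mu-\mu_0)^2}{\tau^2}\Bigr\}.
\]
It remains to bound the exponential moment. We have $Y^2=(|W|-\operatorname{Re}W)/2$, so $Y^2\le\sqrt\mu|N|$ by the triangle inequality. Also $|W|\le(\mu+|\sqrt\mu+N|^2)/2=\operatorname{Re}W+|N|^2/2$, so $Y\le|N|/2$. Applying Young's inequality to each of these two bounds gives
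\[
8\omega Y\le|N|^2/2+C\min\{\omega^2,\omega^{4/3}\mu^{1/3}\}.
\]
Since $\E e^{|N|^2/2}=2$, the variance bound follows.
\end{proof}

\section{Lower Bound: Construction of Moment-Matching Priors}\label{app:mm}

We use Bernstein's inequality: a real trigonometric polynomial $\theta\mapsto U(\theta)$ of degree at most $D$ satisfies $\norm{U'}_\infty\le D\norm U_\infty$.

\begin{lemma}\label{lem:quad}
Let $D\ge10$ be an integer, $B>0$ and $b=\min\{1,B\}$. Suppose that $R\ge3\alpha$ and
\begin{equation}\label{eq:gap}
128DR\le\sqrt{B(b+R)} .
\end{equation}
Then there are a prior $\pi_0$ and a NO prior $\pi_1$ on $[-b,B]$ whose first $D$ moments agree, such that $\pi_0$ is supported on $\{0\}\cup\{|t|\ge R\}$.
\end{lemma}

\begin{proof}
Condition~\eqref{eq:gap} forces $R\le B/4$. Since also $\alpha\le1$, the points $\pm\alpha$, $R$ and $2R$ all lie in $[-b,B]$. Let $J=[-b,B]\cap[-2R,2R]$ and $K=[-b,B]\setminus(-R,R)$, and write $\norm\cdot$ for the supremum norm on $[-b,B]$.

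Substitute $t=-b+(B+b)\sin^2(\theta/2)$ with $\theta\in[0,\pi]$. A polynomial $U$ of degree at most $D$ becomes a trigonometric polynomial of degree at most $D$. On $J$ we have $\sin^2(\theta/2)\le3/4$, so $\theta$ is a $4$-Lipschitz function of $\sin(\theta/2)$ there. Thus $J$ corresponds to a $\theta$-interval of length at most
\[
4\cdot\frac{\sqrt{b+2R}-\sqrt{\max\{b-2R,0\}}}{\sqrt B}\le\frac{16R}{\sqrt{B(b+R)}}\le\frac1{8D}.
\]
By Bernstein's inequality, $U$ varies by at most $\norm U/8$ on $J$.

Let $V$ be a polynomial of degree at most $D$ with $V(0)=0$ and $|V(t)|\le t^2$ on $K$. Write $V(t)=\beta Rt+t^2U(t)$, so that
\begin{equation}\label{eq:U}
|U(t)+\beta R/t|\le1\qquad(t\in K).
\end{equation}
Then $|U|\le1+|\beta|$ on $K$. Comparing each remaining point with $R\in J\cap K$ gives $\norm U\le\frac87(1+|\beta|)$. Applying~\eqref{eq:U} at $R$ and at $2R$, we obtain
\[
|\beta|/2-2\le|U(R)-U(2R)|\le(1+|\beta|)/7 .
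\]
Hence $|\beta|\le6$ and $\norm U\le8$. It follows that $\frac12|V(\alpha)+V(-\alpha)|\le8\alpha^2$.

The linear functional $V(t)/t^2\mapsto\frac12(V(\alpha)+V(-\alpha))$ therefore has norm at most $8\alpha^2$ on a subspace of $C(K)$. By the Hahn--Banach and Riesz theorems, there is a signed measure $\nu=\nu_+-\nu_-$ on $K$ with
\[
\int t^2\,d|\nu|\le8\alpha^2,\qquad\int t^j\,d\nu=\frac{\alpha^j+(-\alpha)^j}2\quad(1\le j\le D).
\]
Its total variation is at most $8\alpha^2/R^2\le1$. So the measures
\[
\tfrac12\nu_+\qquad\text{and}\qquad\tfrac14(\delta_\alpha+\delta_{-\alpha})+\tfrac12\nu_-
\]
have mass at most $1$. Complete them to probability measures $\pi_0$ and $\pi_1$ by adding atoms at $0$. Their first $D$ moments agree, and their common second moment is at most $4\alpha^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:priors}]
We apply Lemma~\ref{lem:quad} with $R=c_2\rho(m)$ and with $D,B$ chosen below. Put $x=D^2/(Bb)$. Condition~\eqref{eq:gap} holds if $R\le x^{-1/2}/128$, and also if $R\le x^{-1}/128^2$. Hence it holds if $R\le2^{-15}(x^{-1/2}+x^{-1})$. So it is enough to arrange that $x=O(\lambda L)$ and then take $c_2$ small.

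Let $Q_i=\E_{t\sim\pi_i}\Poi(\lambda(1+t))$, so that $\Q_{\pi_i}=Q_i^{\otimes n}$. Let $\Delta_j=\E_{\pi_1}t^j-\E_{\pi_0}t^j$. Then $\Delta_j=0$ for $j\le D$, and $|\Delta_j|\le8\alpha^2B^{j-2}$ for $j>D$. We will use
\begin{equation}\label{eq:tail}
\sum_{j>D}\frac{(D/10)^{j-2}}{j!}\le\sum_{j>D}(e/10)^j\le e^{-D}
\end{equation}
and $n\lambda^2\eps^4=(m/m_0)^2\le e^{2\ell}$. Let $A\ge20$ be a large universal constant. The two cases use two standard comparisons of Poisson mixtures, versions of which are also used in~\cite{CDKL22}.

\medskip\noindent\textbf{Case 1 ($\lambda\ge\ell$, or $L=\ell+\ell^{3/2}/\sqrt\lambda$).}
Take $D=\lceil A\ell\rceil$ and $\lambda B^2=D/10$. Then
\[
x\le D^2(B^{-2}+B^{-1})=O\bigl(\lambda\ell+\sqrt\lambda\,\ell^{3/2}\bigr)=O(\lambda L).
\]
The likelihood ratios of $\Poi(\lambda(1+t))$ and $\Poi(\lambda(1+t'))$ with respect to $\Poi(\lambda)$ have inner product $e^{\lambda tt'}$ in $L^2(\Poi(\lambda))$. Also $Q_0\ge\frac12\Poi(\lambda)$, because $\pi_0$ has mass at least $1/2$ at $0$. With~\eqref{eq:tail}, this gives
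\[
n\,\chi^2(Q_1\|Q_0)\le2n\sum_{j>D}\frac{\lambda^j\Delta_j^2}{j!}\le128\,n\lambda^2\alpha^4e^{-D}\le Ce^{(2-A)\ell}.
\]
The $\chi^2$ divergence of the $n$-fold products is $(1+\chi^2(Q_1\|Q_0))^n-1$. For large $A$, their total variation distance is therefore at most $0.01$.

\medskip\noindent\textbf{Case 2 ($\lambda<\ell$ and $L=\ell+\log(1/\eps)$).}
Take $D=\lceil AL\rceil$ and $2\lambda B=D/10$. Then $B\ge1$ and $x=20\lambda D=O(\lambda L)$. The generating function of $Q_1-Q_0$ is
\[
e^{\lambda(z-1)}\sum_{j>D}\frac{\lambda^j\Delta_j}{j!}(z-1)^j .
\]
The coefficient sequence of $e^{\lambda(z-1)}(z-1)^j$ has $\ell_1$ norm at most $2^j$. By subadditivity and~\eqref{eq:tail},
\[
\TV(\Q_{\pi_0},\Q_{\pi_1})\le n\sum_{j>D}\frac{(2\lambda)^j|\Delta_j|}{j!}\le32\,n\lambda^2\alpha^2e^{-D}\le Ce^{(2-A)L}\le0.01 .\qedhere
\]
\end{proof}

\section{Application to Structured Classes}\label{app:app}

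\begin{proof}[Proof of Theorem~\ref{thm:app}]
We may assume that each side of the grid has length at least $2$, so its dimension satisfies $d\le\log_2n$. In case (iv), put $d=1$.

\medskip\noindent\textbf{Upper bound.}
Every member of $\cC$ is a mixture of at most $s$ simple components. In (i) and (ii), a component is uniform on one of at most $n^2$ boxes. In (iii), it is specified by $d$ marginals. In (iv), it lies in the $\ell_1$ unit ball of one of at most $n^2$ subspaces of constant dimension. Discretize the mixing weights and the components to accuracy $\poly(\eps/n)$. This shows that the entropy is $O(sd\log(n/\eps))$ in case (iii) and $O(s\log(n/\eps))$ in the other cases. Now apply Theorem~\ref{thm:main}.

\medskip\noindent\textbf{Lower bound.}
By the assumption on $s$, the entropy is at most $n/800$ and $n$ is large. Also $u\in\cC$. For $m$ a small constant multiple of $m_0$, the divergence $\chi^2(\Q_{\pi_\pm}\|\Q_u)=\cosh^n(\lambda\alpha^2)-1$ is small, so Lemma~\ref{lem:lecam} gives the bound $\Omega(m_0)$. Together with Regime I of Section~\ref{sec:lb}, this yields $T(\cC,\eta,\eps)=\Omega(m^*(n,0,\eta,\eps))$. That accounts for the terms $\sqrt n/\eps^2$ and $n(\xi+\xi^2)$.

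A grid point can be isolated with at most $2d$ cuts, and the uniform distribution on a subcube is a product distribution. So $\cC$ contains every distribution that is constant outside a set of $s'=\lfloor(s-1)/(2d)\rfloor$ points. For a small constant $c'>0$, let
\[
m=c'\max\{\sqrt{ns'}/\eps,\ s'/\eps^2\}/\log n .
\]
It remains to prove the bound $\Omega(m)$, and we may assume that $m\ge m_0$. By Fact~\ref{fact:rho}(iv), $L=O(\log n)$. Hence $\rho(m)\ge A\eps\sqrt{n/s'}$, where $A\to\infty$ as $c'\to0$. So Lemma~\ref{lem:priors} applies. Under $\pi_0$, the expected number of nonzero $t_i$ is at most $4n\alpha^2/(c_2\rho(m))^2\le s'/100$. Thus $\norm P_1\ge1/2$ and $\bar P\in\cC$ with probability at least $0.98$. Lemma~\ref{lem:lecam} gives $T(\cC,0,\eps)>m/4$.

\medskip\noindent\textbf{An efficient reduction.}
Let $H^2(p,q)=\sum_i(\sqrt{p_i}-\sqrt{q_i})^2$. Since $(\sqrt{p_i}+\sqrt{q_i})^2\le4q_i+2|p_i-q_i|$, we have
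\[
R\,\Phi_R(p\|q)\le(4+2R)H^2(p,q).
\]
Let $m=\lceil A(\sqrt{nk}/\eps+(k+\sqrt n)/\eps^2)\rceil$ with $A$ a large constant. For an arbitrary class $\cC$, suppose that a learner takes $m$ samples and always outputs some $q\in\cC$. Suppose also that $H^2(p,q)\le k/m$ with probability at least $0.9$ whenever $p\in\cC$. Run \textsc{Huber-Test} on its output.

Here $R\le2+2n/m$. So when $p\in\cC$ and the learner succeeds, $R\,\Phi_R(p\|q)\le(8+4n/m)k/m\le c_1\eps^2$. When $\TV(p,\cC)>\eps$, we always have $\norm{p-q}_1\ge\eps$. This is therefore a $(0,\eps)$-tester.

Apart from the learner, it runs in time $\poly(m)$. Indeed, $n\le m^2$, and only the first $O(m)$ coefficients $f_j$ are needed. They can be computed to $\poly(m)$ bits from the power series of $\psi$.

\medskip\noindent\textbf{A learner for hierarchical histograms.}
Let $\cC_0\subseteq\cC$ consist of the hierarchical $s$-histograms whose boxes have masses that are multiples of $1/(100sm)$. Output a maximum likelihood element $q$ of $\cC_0$. The log-likelihood is additive over the boxes. Dynamic programming over triples (box, number of pieces, mass) therefore finds $q$ in time $\poly(n,m)=\poly(m)$.

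If $p\in\cC$, then some $h\in\cC_0$ has $\TV(p,h)\le1/(100m)$. At a cost of $0.01$ in probability, we may treat the samples as coming from $h$. Apply Markov's inequality to the square root of the likelihood ratio. A fixed $h'$ is at least as likely as $h$ with probability at most $(1-H^2(h,h')/2)^m$. By a union bound, $H^2(h,q)\le2(\log|\cC_0|+5)/m$ with probability at least $0.99$. Finally, $H^2(p,h)\le1/m$ and $\log|\cC_0|=O(s\log(nm))$. So the reduction applies with $k=O(s\log(n/\eps))$.
\end{proof}

\end{document}
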